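# Near-Optimal Control of Queueing Networks at Any Load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes a $(1+\varepsilon)$-optimal scheduling and routing policy for a Markovian queueing network under long-run average holding cost. For any fixed number of buffers, its running time is polynomial in the input length, in $1/\varepsilon$, and in a condition number that stays bounded for standard multiclass networks as the load $\rho$ approaches $1$. The time is therefore polylogarithmic in $1/(1-\rho)$, whereas dynamic programming needs time polynomial in $1/(1-\rho)$. The guarantee holds at every load $\rho<1$ and for any number of bottlenecks. The same construction describes the achievable region of mean queue lengths, to any accuracy, by a small linear program.

## 1 Introduction

In a queueing network, jobs move between buffers while a controller decides which jobs to serve and where to send them. We use the discrete-time model obtained by uniformizing Poisson arrivals and preemptive exponential services [Ser79]. The buffers are $[d]=\{1,\dots,d\}$, and index $0$ denotes the outside. Let $e_1,\dots,e_d$ be the unit vectors and let $e_0=0$.

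**Definition 1.1 (Network).** A network consists of a finite list $\mathcal A$ of arrival vectors $(a_{0j})_{j\in[d]}$, a finite list $\mathcal S$ of service matrices $(a_{ij})_{i\in[d],\,0\le j\le d}$, and holding costs $c_1,\dots,c_d\ge1$. All entries are nonnegative rationals, and $a_{ii}=0$. Idling is allowed, meaning that $\mathcal S$ is closed under setting rows to zero. A *control* is a pair $a\in\mathcal A\times\mathcal S$. Time is scaled so that $\sum_{i,j}a_{ij}\le 1/2$ for every control.

In each step the controller picks a control $a$. Event $(i,j)$ then occurs with probability $a_{ij}$, and with the remaining probability nothing occurs. Event $(i,j)$ adds $e_j-e_i$ to the state $X\in\mathbb N^d$, unless $i$ is an empty buffer.

This covers multiclass networks, reentrant lines, parallel servers, dispatching of arrivals and dynamic routing. A policy $\Gamma$ may use randomness and the whole history. Starting from $X_0=0$, define

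$$J(\Gamma)=\limsup_{T\to\infty}\frac1T\sum_{t<T}\mathbb E[c\cdot X_t],\qquad q_i(\Gamma)=\limsup_{T\to\infty}\frac1T\sum_{t<T}\mathbb E[X_{t,i}],\qquad J^*=\inf_\Gamma J(\Gamma).$$

**Definition 1.2 (Load, cf. [Har00]).** A *static plan* of load $r$ is a circulation $(F_{ij})$ on $\{0,\dots,d\}$ whose row $0$ lies in $\operatorname{conv}\mathcal A$ and whose other rows form a matrix in $r\cdot\operatorname{conv}\mathcal S$. The load $\rho$ of the network is the least such $r$. We assume $0<\rho<1$ and write $R=1/(1-\rho)$.

An optimal static plan immediately gives a stable policy.

**Proposition 1.3 (Static policy [Jac57]).** Draw controls independently with mean $\bar a_{0j}=F_{0j}$ and $\bar a_{ij}=F_{ij}/\rho$ for $i\ge1$. The resulting chain has stationary distribution $\pi(x)=(1-\rho)^d\rho^{x_1+\dots+x_d}$.

Optimal policies are much harder to find. For a single station, an index rule is optimal [Kli74]. For closed networks of unbounded size, the problem is EXP-complete [PT99]. For an open network with $d$ buffers, one can truncate the state space and solve a finite Markov decision process. The queues have length of order $R$, so the truncated box has at least on the order of $R^d$ states. This can be exponential in the number of bits of the arrival rates, even when the rest of the network is fixed.

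**Heavy-traffic theory.** Harrison's Brownian approximation [Har88] replaces the network by a diffusion control problem as $\rho\to1$. When there is effectively one bottleneck, this yields explicit asymptotically optimal policies [Sto04, AK05]. For a broad class of networks with several bottlenecks, Budhiraja and Ghosh [BG12] proved convergence of the optimal discounted cost. These limit theorems do not give a running time or an approximation ratio at a specified load. For input-queued switches, policies within a constant factor of optimal in heavy traffic are known [SWZ14, MS16].

**Achievable regions and approximate dynamic programming.** Bertsimas, Paschalidis and Tsitsiklis [BPT94] and Kumar and Kumar [KK94] used potential functions to obtain small polyhedra containing the achievable vectors $q(\Gamma)$. The description in [BPT94] is exact for one station, but it is only a relaxation for general networks. Approximate linear programming [dFVR03] has guarantees that depend on how well the chosen basis fits the unknown value function. Reinforcement learning [DG22] performs well on benchmarks, without an approximation ratio.

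This leaves a basic question. Can a $(1+\varepsilon)$-optimal policy be computed without paying a power of $R$? To our knowledge, this was open even for general networks with two stations and a fixed number of classes.

### 1.1 Our Contributions

We answer the question affirmatively. Our bounds involve a condition number $\kappa$ (Definition 2.1). It requires that the costs are at most $\kappa$ and that some optimal static plan sends flow at least $1/\kappa$ out of every nonempty set of buffers. In a multiclass network with fixed routing where every class receives traffic, $\kappa$ stays bounded as the arrival rates are scaled up to capacity.

**Theorem 1.4 (Informal version of Theorem 5.3).** A policy $\Gamma$ and a number $V$ with $J^*\le J(\Gamma)\le V\le(1+\varepsilon)J^*$ can be computed deterministically by solving a linear program with

$$|\mathcal A|\,|\mathcal S|\cdot(d\kappa/\varepsilon)^{O(d^2)}\cdot\log^{5d}\!\Big(\frac e{1-\rho}\Big)$$

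variables and constraints.

The feasible set of this program does not depend on the cost vector. This gives a second result.

**Theorem 1.5 (Informal version of Corollary 5.4).** A linear program of this size projects onto a polyhedron $\mathcal P\subset\mathbb R^d$ with two properties. Every point of $\mathcal P$ is matched or improved by some policy. Every achievable vector $q$ is matched by a point of $\mathcal P$ up to an excess of $\varepsilon\sum_i q_i$ in each coordinate.

The dependence on $\kappa$ is polynomial rather than logarithmic. Networks in which some buffer is unused by every optimal static plan are not covered. The constants are large, and we make no claim about practical speed.

**Our Techniques.** We start from the linear program for stationary state-action frequencies [Man60], which has variables for every state. Holding $\varepsilon R$ extra jobs in each buffer costs little. We can therefore translate any solution by a random vector of that size, which makes it smooth at scale $\varepsilon R$. If the solution is supported on a box of side about $R$, it is then essentially a polynomial of low degree, and we can optimize over its coefficients. Smoothing by translation is familiar from Krylov's work on Bellman equations [Kry00]. Korda, Henrion and Jones [KHJ16] used polynomial densities of occupation measures to design controllers for deterministic systems.

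The main difficulty is to confine a near-optimal policy to such a box. A policy may leave the box and return in about $R$ steps, while draining a congested network takes about $R^2$ steps. So we cannot afford to drain the network at every exit. Instead, we simulate each excursion outside the box and replace it by a straight path with the same total mean displacement. Because the means match, the squared coupling error grows only linearly in the time spent outside. Gopi, Lee and Wutschitz [GLW21] use this cancellation between mean-matched couplings for sums of independent variables in privacy accounting. Our errors are adaptive, so we use a martingale version.

We drain the network only when the coupling error becomes noticeable. A Poincaré inequality shows that the cost of draining can be charged to the squared error.

## 2 Queueing Preliminaries

We write $|x|$ for the $\ell_1$ norm, $\|x\|$ for the Euclidean norm and $\mathbf 1$ for the all-ones vector. Vector inequalities are coordinatewise, and logarithms are natural. A control *serves* buffer $i$ if its row $i$ is nonzero. Since idling is allowed, any policy can be assumed to serve only nonempty buffers.

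**Definition 2.1 (Condition number).** An integer $\kappa\ge2$ is a condition number of the network if $c\le\kappa\mathbf 1$ and some static plan $F$ of load $\rho$ satisfies

$$\sum_{i\in U,\ j\in\{0,\dots,d\}\setminus U}F_{ij}\ \ge\ \frac1\kappa\qquad\text{for every nonempty }U\subseteq[d].\tag{1}$$

The load, the least such $\kappa$ and a corresponding $F$ can be computed by linear programming. We fix this $F$ throughout. Taking $U=[d]$ shows that $\rho\ge1/\kappa$.

We let the controller observe each event, including an event at an empty buffer. This adds no power, because the controller can sample the event from its conditional law given the observed transition. It allows a policy to maintain a fictitious copy of the network, a device also used in [SWZ14].

**Lemma 2.2 (Monotonicity).** If $x\le x'$ and the same event is applied to both states, the inequality is preserved.

*Proof.* The two states move identically unless the event is $(i,j)$ with $x_i=0<x_i'$. In that case $x$ does not move, and the only coordinate of $x'$ that decreases is $x'_i$, which stays nonnegative. ∎

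The next lemma, proved in Appendix A, lets us measure all errors in units of $R$.

**Lemma 2.3.** $\ R/(4d^3\kappa^3)\le J^*\le d\kappa R$.

## 3 Flows with Resets

Fix $\theta\in(0,1)$ and put $s=2\lfloor\theta R\rfloor$. To *drain* the network means to run the static policy until $X\le s\mathbf 1$. Define

$$\Phi(x)=A\,R\,(|x|+R)^2,\qquad\text{where } A\ge144\,d^7\kappa^3\,(2/\theta)^d\log^2(eR).\tag{2}$$

The following bound is proved in Appendix A.

**Lemma 3.1 (Cost of draining).** If draining from state $x$ takes $\tau$ steps, then $\mathbb E\sum_{t<\tau}|X_t|\le\Phi(x)$.

Our policies keep a *shadow state* $z\in\mathbb N^d$ with $X\le z+s\mathbf 1$. The shadow changes in two ways.

- A *move* is a pair $o=(a,u)$ of a control and a vector $u\in\{0,1\}^d$ of fictitious jobs. It is *legal* at $z$ if $z_i+u_i\ge1$ for every buffer $i$ served by $a$. It displaces $z$ by $u+e_j-e_i$ with probability $a_{ij}$, and by $u$ otherwise. Let $p_o$ be the law of this displacement, and let $O$ be the set of moves.
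- A *reset* drains the real network. Afterwards the shadow may be placed anywhere in $\mathbb N^d$.

The law $p_o$ does not depend on $z$, and a legal move remains legal when $z$ increases.

**Definition 3.2 (Flow).** A *flow* is a finitely supported function $\varphi\ge0$ on $\mathbb N^d\times(O\cup\{\mathrm{reset}\})$, extended by zero outside $\mathbb N^d$, such that:

1. $\varphi(z,o)=0$ whenever $o$ is a move that is illegal at $z$;
2. $\sum_z\sum_{o\in O}\varphi(z,o)=1$;
3. for all $z$,
$$\beta(z):=\varphi(z,\mathrm{reset})+\sum_{o\in O}\varphi(z,o)-\sum_{o\in O}\sum_v p_o(v)\,\varphi(z-v,o)\ \ge\ 0.$$

Its *performance vector* is

$$q_i(\varphi)=\sum_z\sum_{o\in O}\varphi(z,o)\,(z_i+s)+\sum_z\varphi(z,\mathrm{reset})\,\Phi(z+s\mathbf 1).$$

Summing over $z$ gives $\sum_z\beta(z)=\sum_z\varphi(z,\mathrm{reset})$. We interpret $\beta(z)$ as the rate at which resets land at $z$.

> **Algorithm 1. RunFlow$(\varphi)$: the policy of a flow**
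>
> Sample $(z,o)$ from $\varphi$ restricted to moves. Then repeat:
>
> 1. If $o=(a,u)$ is a move, apply control $a$ for one step. Add $u$ to $z$, and also add $e_j-e_i$ if event $(i,j)$ occurred.
> 2. If $o$ is a reset, drain the network and sample a new $z$ proportionally to $\beta$.
> 3. Sample a new $o$ proportionally to $\varphi(z,\cdot)$.

**Lemma 3.3.** The policy $\Gamma=\mathrm{RunFlow}(\varphi)$ satisfies $q(\Gamma)\le q(\varphi)$, and hence $J(\Gamma)\le c\cdot q(\varphi)$.

*Proof.* The inequality $X\le z+s\mathbf 1$ holds initially and after each reset. Legal moves preserve it by Lemma 2.2.

The pairs $(z,o)$ form a finite Markov chain. By the definition of $\beta$, the measure $\varphi$ is invariant for this chain. We start from its restriction to moves, which has mass one. By Kac's formula, every subsequent move has this same distribution, and the expected number of resets from $z$ between consecutive moves is at most $\varphi(z,\mathrm{reset})$.

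A move from $z$ contributes at most $z_i+s$ to $\sum_tX_{t,i}$. By Lemma 3.1, a reset from $z$ contributes at most $\Phi(z+s\mathbf 1)$ in expectation. The first $T$ real steps are complete once $T$ moves have been made. Therefore $\sum_{t<T}\mathbb E X_{t,i}\le Tq_i(\varphi)$. ∎

## 4 Numerical optimization of flows

Given $\varepsilon\in(0,1]$, set $\theta=\varepsilon/(60d^4\kappa^5)$ and choose

$$K\ge\frac{10^4d^4\kappa^2AR}{\theta^3},\qquad L=3K,\qquad \eta=\frac{\theta R}{2d\kappa\,(L+1)^d\,\Phi((L+s)\mathbf 1)},\qquad D\ge2\Big(\frac{2L}{\theta R}\Big)^2\log\frac1\eta.\tag{3}$$

We take $A$, $K$ and $D$ to be even integers within a factor $2$ of their lower bounds. Then $D\le(d\kappa/\varepsilon)^{O(d)}\log^5(eR)$.

Let $\Omega=\{0,\dots,L\}^d$. For a move $o$, let $\Omega_o$ be the box of all $z\in\{0,\dots,L-2\}^d$ at which $o$ is legal. Displacements lie in $\{-1,0,1,2\}^d$, so $o$ maps $\Omega_o$ into $\Omega$.

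Let $\mathcal C$ be the cone of nonnegative combinations of the Bernstein polynomials

$$\prod_{i=1}^d(z_i+2)^{k_i}(L+2-z_i)^{D-k_i},\qquad k\in\{0,\dots,D\}^d.$$

Every member of $\mathcal C$ is nonnegative on $[-2,L+2]^d$.

> **Algorithm 2. SolveNetwork: optimizing over polynomial flows**
>
> **Input:** a network with condition number $\kappa$, and an accuracy $\varepsilon$.
>
> 1. Take as unknowns the coefficients of polynomials $r,b\in\mathcal C$ and $f_o\in\mathcal C$ for $o\in O$.
> 2. Impose the polynomial identity
> $$r(z)+\sum_of_o(z)=b(z)+\sum_o\sum_vp_o(v)\,f_o(z-v).\tag{4}$$
> 3. Define $\varphi$ to be zero outside $\Omega$, and for $z\in\Omega$ put
> $$\varphi(z,o)=f_o(z)\,\mathbb 1[z\in\Omega_o],\qquad \varphi(z,\mathrm{reset})=r(z)+\sum_of_o(z)\,\mathbb 1[z\notin\Omega_o].$$
> 4. Impose $\sum_z\sum_{o\in O}\varphi(z,o)=1$, and minimize $c\cdot q(\varphi)$.
>
> **Output:** the optimal value $V$ and the policy $\mathrm{RunFlow}(\varphi)$.

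This is a linear program with $(|O|+2)(D+1)^d$ nonnegative variables and at most $(D+1)^d+1$ equations. The coefficients in Step 4 are sums of explicit polynomials over boxes. Faulhaber's formula evaluates them exactly without listing the states.

**Lemma 4.1.** Every feasible solution defines a flow.

*Proof.* Conditions 1 and 2 hold by construction. Outside $\Omega$, all terms of $\beta$ vanish. For $z\in\Omega$, the positive terms of $\beta(z)$ add up to the left side of (4). Every relevant $z-v$ lies in $[-2,L+2]^d$, so $\varphi(z-v,o)\le f_o(z-v)$. Hence $\beta(z)\ge b(z)\ge0$. ∎

## 5 Error analysis

It remains to show that the program has a near-optimal solution. The key lemma provides a near-optimal flow with small support.

**Lemma 5.1 (Confinement).** There is a flow $\psi$ supported on $\{|z|\le2K\}$ such that

$$\sum_z\sum_{o\in O}\psi(z,o)\,c\cdot z\le J^*+9d\kappa^2\theta R,\qquad \sum_z\psi(z,\mathrm{reset})\,\Phi(z)\le\frac{\theta R}{4d\kappa}.$$

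*Proof.* Put $g=J^*+\theta R\le2d\kappa R$. Take a policy of cost less than $g$ that serves only nonempty buffers, and let $X_t,a_t$ be its states and controls. For all large $T$ we have $\sum_{t<T}\mathbb E[c\cdot X_t]\le gT$.

Call a step $t<T$ *far* if $c\cdot X_t>K$, and *near* otherwise. The number $n$ of far steps satisfies

$$\mathbb E n\le\frac{gT}K\le\frac{\theta^3T}{5000\,d^3\kappa A}.\tag{5}$$

Write $\bar v(a)=\sum_{i,j}a_{ij}(e_j-e_i)$ for the mean displacement under control $a$. The mean squared norm of this displacement is at most $1$, since $\sum a_{ij}\le1/2$.

**The reference path.** An *excursion* is a maximal interval $[t_0,t_1)$ of far steps. Let $T'$ be the start of the excursion with $t_1=T$ if there is one, and let $T'=T$ otherwise. Then $T'\ge T-n$.

Define $\hat y_t=X_t$, except that on each excursion with $t_1<T$ we interpolate linearly between $X_{t_0}$ and $X_{t_1}$. Let $y_t=\lfloor\hat y_t\rfloor$. One step changes $c\cdot X$ by at most $\kappa$, so both endpoints of such an excursion have cost at most $K+\kappa$. Thus for $t<T'$,

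$$c\cdot y_t\le K+\kappa\qquad\text{and}\qquad c\cdot y_t\le c\cdot X_t+\kappa\,\mathbb 1[t\text{ far}].\tag{6}$$

**The shadow.** We generate $X$ together with a shadow $Z$ starting at $0$. At each time $t<T$ we do the following.

1. If $|Z-y_t|>\theta(|y_t|+R)$, reset the shadow to $y_t$.
2. If an excursion starts at $t$, generate $X$ through the end of that excursion. If it ends at $T$, stop.
3. Make a move. If $t$ is near, use the control $a_t$ and the same event as $X$. If $t$ lies in an excursion $[t_0,t_1)$, use the control $a_{t'}$ for a fresh uniform $t'\in[t_0,t_1)$, with a fresh event. In both cases set $u_i=1$ exactly when the control serves $i$ and $Z_i=0$.

At the end, reset the shadow to $0$.

The value $y_t$ is known when Step 1 needs it. Each move is legal, and given everything generated before its event, its displacement has law $p_o$. The shadow makes a closed walk with $T'$ moves.

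Let $\psi(z,o)$ be the expected number of times that option $o$ is taken at $z$, divided by $\mathbb ET'$. In a closed walk, departures from each state equal arrivals to it. So $\psi$ is a flow, with $\beta$ counting the landings of resets. By (6) and Step 1, every visited state satisfies

$$|Z|\le(1+\theta)(K+\kappa)+\theta R+d+1\le2K.$$

**Holding cost.** A move at time $t$ starts from a state with

$$c\cdot Z\le c\cdot y_t+\kappa\theta(|y_t|+R)\le(1+\kappa\theta)\,c\cdot y_t+\kappa\theta R.$$

By (5) and (6), the expected total over all moves is at most

$$(1+\kappa\theta)(gT+\kappa\,\mathbb En)+\kappa\theta RT\le(J^*+5d\kappa^2\theta R)\,T.$$

Dividing by $\mathbb ET'\ge(1-\theta)T$ and using $J^*\le d\kappa R$ gives the first claim.

**Coupling error.** The resets in Step 1 divide time into *epochs*, the last of which we extend to $T$. Consider an epoch $[\tau,\tau')$ that ends with such a reset, and let $\mu$ be the value of $Z-y_{\tau'}$ just before it. The epoch contains a far step, since otherwise $Z$ would equal $y$ throughout. So there are at most $n$ such epochs. We claim that

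$$\mathbb E\sum|\mu|^2\le180\,d^2\,\mathbb En,\tag{7}$$

where the sum is over these epochs.

Let $\xi_t$ be the displacement caused by the shadow's event at time $t$, excluding $u$. Put

$$N_t=\sum_{t'=\tau}^{t-1}\xi_{t'}-(y_t-y_\tau),\qquad H=\max_{\tau\le t\le\tau'}\|N_t\|_\infty.$$

Within the epoch, $Z-y_t$ equals $N_t$ plus the fictitious jobs added so far. Just before the last such addition to buffer $i$, we have $Z_i=0\le y_{t,i}$. So at most $H$ jobs were added to that buffer earlier in the epoch, and at most $H+1$ in total. It follows that $|\mu|\le d(2H+1)$.

For an excursion $[t_0,t_1)$, define

$$w=\frac1{t_1-t_0}\sum_{t=t_0}^{t_1-1}\bar v(a_t),\qquad \Delta=\sum_{t=t_0}^{t_1-1}\big(X_{t+1}-X_t-\bar v(a_t)\big).$$

The difference $\xi_t-(\hat y_{t+1}-\hat y_t)$ is zero at near steps. At far steps it equals

$$(\xi_t-w)-\frac{\Delta}{t_1-t_0}.$$

Rounding $\hat y$ to $y$ changes each coordinate of $N_t$ by less than $1$. Therefore $H\le1+H_1+H_2+H_3$, with the following three terms.

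- $H_1$ is the largest norm of a partial sum of the vectors $\xi_t-w$ over the far steps of the epoch. Given everything generated before Step 3, such a vector has mean zero and mean squared norm at most $1$.
- $H_2$ is the largest norm of a partial sum of the vectors $\Delta$ over excursions that start in the epoch. A partly completed excursion gives a convex combination of two consecutive partial sums, so it is covered too. Given everything generated before Step 2, optional stopping shows that $\Delta$ has mean zero and mean squared norm at most the expected length of its excursion.
- $H_3$ accounts for an excursion already in progress at time $\tau$. It equals $\|\Delta\|$ times the fraction of that excursion that lies in the epoch.

The epoch containing step $t$ is known after Step 1. So for each fixed epoch index, the first two sequences of partial sums are martingales. Doob's $L^2$ inequality, summed over all epochs, gives $\mathbb E\sum H_1^2\le4\,\mathbb En$ and $\mathbb E\sum H_2^2\le4\,\mathbb En$. The fractions of any one excursion add up to at most $1$, so $\mathbb E\sum H_3^2\le\mathbb En$. Finally,

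$$|\mu|^2\le d^2(3+2H_1+2H_2+2H_3)^2\le4d^2\big(9+4H_1^2+4H_2^2+4H_3^2\big).$$

Summing and taking expectations gives (7).

**Cost of resets.** At a reset in Step 1 we have $|\mu|>\theta(|y_t|+R)$. Hence $|Z|+R\le2|\mu|/\theta$ and $\Phi(Z)\le4AR|\mu|^2/\theta^2$. By (5) and (7), the expected sum of $\Phi(Z)$ over these resets is at most

$$\frac{720\,d^2AR}{\theta^2}\,\mathbb En\le\frac{\theta RT}{6d\kappa}.$$

The final reset adds an amount bounded independently of $T$. Dividing by $\mathbb ET'\ge(1-\theta)T$ and taking $T$ large gives the second claim. ∎

We now turn $\psi$ into polynomials, using Landau's kernel from the proof of the Weierstrass approximation theorem.

**Lemma 5.2 (Smoothing).** The optimal value in Algorithm 2 satisfies $V\le J^*+15d\kappa^2\theta R$.

*Proof.* Let

$$k(t)=k_0\Big(1-\frac{(t-s/2)^2}{(2L)^2}\Big)^{D/2},\qquad \mathcal K(v)=\prod_{i=1}^dk(v_i),$$

where $k_0$ is chosen so that $\sum_{t=0}^sk(t)=1$. Since $s$ is even, $k_0=k(s/2)\le1$. With $\psi$ from Lemma 5.1 and its function $\beta$, define

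$$f_o(z)=\sum_x\psi(x,o)\,\mathcal K(z-x),\quad r(z)=\sum_x\psi(x,\mathrm{reset})\,\mathcal K(z-x),\quad b(z)=\sum_x\beta(x)\,\mathcal K(z-x).$$

Convolving the definition of $\beta$ with $\mathcal K$ gives (4).

Only states with $|x|\le2K$ contribute to these sums. For such $x$, the polynomial $k(z_i-x_i)$ is a positive multiple of a product of $D$ affine factors $2L\pm(z_i-x_i-s/2)$. Each factor is nonnegative on $[-2,L+2]$, so it is a nonnegative combination of $z_i+2$ and $L+2-z_i$. Hence $f_o,r,b\in\mathcal C$.

To bound the objective, split the pairs $(x,z)$ with $z\in\Omega$ into two groups.

First suppose $z-x\in\{0,\dots,s\}^d$. These pairs form a weighted average of translates of $\psi$. A translated move $o$ lies in $\Omega_o$, since legality is preserved and $2K+s\le L-2$. So these pairs contribute move mass exactly $1$. Because $2ds\le4d\theta R\le R$, we have

$$c\cdot(z+s\mathbf 1)\le c\cdot x+4d\kappa\theta R,\qquad \Phi(z+s\mathbf 1)\le4\Phi(x).$$

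By Lemma 5.1 and $|c|\le d\kappa$, their contribution to the objective is at most

$$J^*+9d\kappa^2\theta R+4d\kappa\theta R+\theta R.$$

For every other pair, some coordinate satisfies $|z_i-x_i-s/2|\ge s/2+1>\theta R$. By (3),

$$\mathcal K(z-x)\le\exp\Big(-\frac D2\Big(\frac{\theta R}{2L}\Big)^2\Big)\le\eta.$$

The total mass of $\psi$ is at most $2$, by Lemma 5.1 and $\Phi\ge R$. A unit of mass anywhere in $\Omega$ adds at most $d\kappa\,\Phi((L+s)\mathbf 1)$ to the objective. By the choice of $\eta$, these pairs contribute at most $\theta R$.

The total move mass is at least $1$. Dividing all the polynomials by it gives a feasible solution without increasing the objective. ∎

**Theorem 5.3.** Given a network with load $\rho<1$ and condition number $\kappa$, and a rational $\varepsilon\in(0,1]$, Algorithm 2 outputs $V$ and a policy $\Gamma$ with

$$J^*\le J(\Gamma)\le V\le(1+\varepsilon)J^*.$$

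Its running time is $(d\kappa/\varepsilon)^{O(d^2)}\log^{O(d)}(eR)$ times a polynomial in the input length. The expected computation performed by $\Gamma$ during the first $T$ steps is at most $T$ times a bound of the same form.

*Proof.* Lemmas 3.3 and 4.1 give $J(\Gamma)\le V$. By Lemmas 5.2 and 2.3,

$$V-J^*\le15d\kappa^2\theta R=\frac{\varepsilon R}{4d^3\kappa^3}\le\varepsilon J^*.$$

The size of the program was computed in Section 4, and $|O|=2^d|\mathcal A||\mathcal S|$. Its coefficients have bit length polynomial in $d$, $D$, $\log L$ and the input length. Polynomial-time linear programming gives the stated running time.

To run $\Gamma$, we evaluate the computed polynomials and sample from $\varphi$ and $\beta$. Both functions are polynomial on each cell of a partition of $\Omega$ into $2^{O(d)}$ boxes. So we can compute the mass of any sub-box exactly and sample by bisection. The expected number of resets per move is at most $V/\min\Phi\le1$. ∎

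**Corollary 5.4 (Achievable region).** Increase $\kappa$ if necessary so that $\kappa\ge1+2/\varepsilon$. Let $\mathcal P$ be the set of vectors $q(\varphi)$ over all feasible solutions of Algorithm 2.

1. For every $p\in\mathcal P$, some policy $\Gamma$ satisfies $q(\Gamma)\le p$.
2. For every policy with a finite vector $q$ of mean queue lengths, some $p\in\mathcal P$ satisfies $p\le q+\varepsilon|q|\mathbf 1$.

*Proof.* The first statement follows from Lemmas 3.3 and 4.1.

For the second, let $\omega$ be a probability vector and take the costs $c=\mathbf 1+(\kappa-1)\omega$. They lie in $[1,\kappa]$, and $\mathcal P$ does not depend on them. Lemma 2.3 with unit costs gives $15d\kappa^2\theta R\le|q|$. So Lemma 5.2 provides $p\in\mathcal P$ with $c\cdot p\le c\cdot q+|q|$. Since $p\ge0$,

$$\omega\cdot(p-q)\le\frac{2|q|}{\kappa-1}\le\varepsilon|q|.$$

By linear programming duality,

$$\min_{p\in\mathcal P}\max_i\,(p_i-q_i)=\max_\omega\min_{p\in\mathcal P}\,\omega\cdot(p-q)\le\varepsilon|q|.\qquad∎$$

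## Appendix A. Missing Proofs

### A.1 A fact about static plans

For $g\in\mathbb R^{\{0,\dots,d\}}$, write $Q(g)=\sum_{i,j}F_{ij}(g_i-g_j)^2$.

**Lemma A.1.** For every $i$, we have $(g_i-g_0)^2\le d^3\kappa\,Q(g)$.

*Proof.* Call an edge heavy if $F_{ij}\ge1/(d^2\kappa)$. By (1), a heavy edge leaves every nonempty subset of $[d]$. So $i$ is joined to $0$ by a path of at most $d$ heavy edges. Apply Cauchy–Schwarz along this path. ∎

### A.2 Proof of Lemma 2.3

For the upper bound, couple the static policy started at $0$ with a stationary copy, using the same events. Lemma 2.2 and Proposition 1.3 give $\mathbb E[c\cdot X_t]\le d\kappa\rho/(1-\rho)\le d\kappa R$.

The lower bound is the usual quadratic drift argument for a workload. The dual of the linear program defining $\rho$ gives a vector $m$, with $m_0=0$, such that every control satisfies

$$\sum_ja_{0j}m_j\ge\rho,\qquad \sum_{i\ge1}\sum_ja_{ij}(m_i-m_j)\le1.\tag{8}$$

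We first bound $m$. For $i\ge1$, put $h_i=\sum_jF_{ij}(m_i-m_j)$. Since $F$ is a circulation, $\sum_ih_i=\sum_jF_{0j}m_j\ge\rho$. Since rows may be set to zero, (8) shows that the sum of any subset of the $h_i$ is at most $\rho$. Thus $h_i\ge0$ and $\sum_ih_i=\rho$.

If $\min_im_i$ were negative, an edge of $F$ leaving the set of minimizers would give some $h_i<0$. Hence $m\ge0$. The circulation property also gives $Q(m)=2\sum_im_ih_i\le2\|m\|_\infty$. Lemma A.1 now yields $\|m\|_\infty\le2d^3\kappa$.

Take a policy of finite cost that serves only nonempty buffers, and let $W_t=m\cdot X_t\ge0$. By (8), each increment of $W$ has conditional mean at least $-1/R$. Its conditional second moment is at least $\sum_ja_{0j}m_j^2\ge\rho^2$.

For $M>\|m\|_\infty$, let $G(w)=w^2$ on $[0,M]$ and $G(w)=2Mw-M^2$ beyond. This function is convex and $0\le G'(w)\le2w$. Therefore

$$\mathbb E[G(W_{t+1})-G(W_t)]\ge\rho^2\Pr\big[W_t\le M-\|m\|_\infty\big]-\frac{2\,\mathbb EW_t}R\ge\rho^2-\Big(\frac1{M-\|m\|_\infty}+\frac2R\Big)\mathbb EW_t.$$

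Finite cost and $G(w)\le2Mw$ imply $\liminf_T\mathbb E\,G(W_T)/T=0$. Averaging over $t<T$ and then letting $M\to\infty$ gives

$$\limsup_{T\to\infty}\frac1T\sum_{t<T}\mathbb EW_t\ge\frac{\rho^2R}2.$$

The claim follows from $W_t\le2d^3\kappa\,(c\cdot X_t)$ and $\rho\ge1/\kappa$. ∎

### A.3 Proof of Lemma 3.1

Let $P$ be the transition operator of the static policy. For $x\in\mathbb N^d$, the stationary probability of the transition $x+e_i\to x+e_j$ is $\pi(x+e_i)\bar a_{ij}=\pi(x)F_{ij}$. So for bounded $f$, the Dirichlet form is

$$\mathcal E(f)=\langle f,(I-P)f\rangle_\pi=\frac12\sum_x\pi(x)\,Q\big((f(x+e_i))_{i=0}^d\big).$$

**A Poincaré inequality.** In one dimension,

$$\rho^{x/2}(f(x)-f(0))=\sum_{y<x}\rho^{(x-y)/2}\cdot\rho^{y/2}(f(y+1)-f(y)).$$

We have $\sum_{k\ge1}\rho^{k/2}\le2R$. By Young's convolution inequality, $\operatorname{Var}f\le4R^2\,\mathbb E(f(x+1)-f(x))^2$ under the geometric law. Tensorizing the variance and applying Lemma A.1 gives

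$$\operatorname{Var}_\pi f\le4R^2\sum_{i=1}^d\mathbb E_\pi\big(f(x+e_i)-f(x)\big)^2\le8d^4\kappa R^2\,\mathcal E(f).\tag{9}$$

**The draining time.** Let $B=\{0,\dots,s\}^d$. Since $s+1>\theta R$,

$$\pi(B)=(1-\rho^{s+1})^d\ge(1-e^{-\theta})^d\ge(\theta/2)^d.$$

If $f$ vanishes on $B$, Cauchy–Schwarz gives $\operatorname{Var}_\pi f\ge\pi(B)\|f\|_\pi^2$.

The chain holds with probability at least $1/2$, so $2P-I$ is a Markov operator preserving $\pi$. It is therefore a contraction on $L^2(\pi)$, which gives $\|Pf\|_\pi^2\le\|f\|_\pi^2-\mathcal E(f)$.

The functions $f_t(x)=\Pr_x[\tau>t]$ vanish on $B$ and satisfy $f_{t+1}=\mathbb 1_{B^c}Pf_t$. Put $T_0=16d^4\kappa R^2(2/\theta)^d$ and $\Lambda=\log(1/\pi(x))$. By (9), $\|f_t\|_\pi^2\le e^{-2t/T_0}$, and hence

$$\Pr_x[\tau>t]\le e^{\Lambda/2-t/T_0}.\tag{10}$$

**The number of jobs.** Let the static policy continue past $\tau$. By stationarity of $\pi$, for all $t$ and $k$,

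$$\Pr_x[|X_t|\ge k]\le\frac{\pi(\{y:|y|\ge k\})}{\pi(x)}\le d\,e^{\Lambda-k/(dR)}.\tag{11}$$

The probability of an intersection of two events is at most the geometric mean of their probabilities. Using (10) and (11), each capped at $1$, we obtain

$$\mathbb E\sum_{t<\tau}|X_t|=\sum_{t\ge0}\sum_{k\ge1}\Pr_x[\tau>t,\ |X_t|\ge k]\le T_0(\Lambda+3)\cdot dR\,(\Lambda+\log d+2)\le dRT_0(\Lambda+d+2)^2.$$

Finally, $\Lambda=d\log R+|x|\log(1/\rho)\le d\log R+\kappa|x|/R$, so

$$\Lambda+d+2\le3d\kappa\log(eR)\,\frac{|x|+R}R.$$

Substituting gives the bound $144\,d^7\kappa^3(2/\theta)^d\log^2(eR)\,R\,(|x|+R)^2\le\Phi(x)$. ∎
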